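\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[headings]{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\p{\partial}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Hy{\mathbb H}
\newcommand\CP{\mathbb{CP}^2}
\newcommand\CPb{\overline{\mathbb{CP}}{}^2}
\newcommand\Ric{\operatorname{Ric}}

\title{Every four-manifold with boundary is stably Poincar\'e--Einstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact connected $4$-manifold with non-empty boundary carries a conformally compact Einstein metric after finitely many blow-ups, and also after connected sum with one copy of $S^2\times S^2$ for each $3$-handle. The existence of such a metric therefore places no restriction on the stable diffeomorphism type.
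\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact smooth $4$-manifold with non-empty boundary $M$. A \emph{defining function} is a smooth function $w\ge 0$ on $X$ which vanishes exactly on $M$, to first order. A metric $g$ on the interior $\mathring X$ is \emph{conformally compact Einstein} (CCE), or \emph{Poincar\'e--Einstein}, if
\[
\Ric_g=-3g
\]
and $w^2g$ extends to a metric on $X$. The conformal class induced on $M$ is the \emph{conformal infinity} of $g$. The model is the hyperbolic metric on the ball.

Most work on existence starts from a given conformal infinity. There is a perturbation theory \cite{GL,Bi,Lee}, and there are global results on the ball for classes of positive Yamabe invariant; see \cite{An2} and, more recently, \cite{CG,Lo,MWYZ}. For such classes there are also obstructions. Witten and Yau \cite{WY} showed that $M$ must be connected and that $\pi_1(M)$ must map onto $\pi_1(X)$. Following \cite{GH}, Gursky, Han and Stolz \cite{GHS} attached an integer $I(X,h)$ to a spin manifold $X$ and a Yamabe positive metric $h$ on $M$. They proved that it vanishes if $[h]$ is the conformal infinity of a CCE metric on $X$.

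These theorems restrict the pair $(X,h)$. They leave open whether the topology of $X$ alone can rule out a CCE metric. For closed $4$-manifolds topology does rule out Einstein metrics, and blowing up is the standard way to make this happen. If $Y$ is closed and oriented, then $Y\#k\CPb$ violates the Hitchin--Thorpe inequality \cite{Hi} for large $k$, and Seiberg--Witten theory often gives an obstruction sooner \cite{LeB}. The familiar CCE $4$-manifolds, on the other hand, belong to special families: convex cocompact hyperbolic manifolds, disk bundles over surfaces (see \cite{HP,LL}), certain plumbings \cite{CS}, Dehn fillings \cite{Cr}, and boundary connected sums of these \cite{MP}.

We show that every $4$-manifold with boundary occurs, up to stabilization.

\begin{thm}\label{main}
Let $X$ be a compact connected smooth $4$-manifold with non-empty boundary.
\begin{enumerate}
\item[(a)] For all sufficiently large $k$, both $X\#k\CP$ and $X\#k\CPb$ carry CCE metrics.
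\item[(b)] If $X$ has a handle decomposition with $m$ handles of index $3$ and none of index $4$, then $X\#k(S^2\times S^2)$ carries a CCE metric for every $k\ge m$.
\end{enumerate}
\end{thm}

Here $X$ need not be orientable and its boundary need not be connected. A handle decomposition as in (b) always exists. The metrics we construct are smoothly conformally compact and nondegenerate (Definition \ref{nondeg}), so by \cite{Bi,Lee} all nearby conformal infinities are filled as well.

In particular, the obstruction that blow-ups create on a closed manifold disappears when a single ball is removed.

\begin{cor}\label{corA}
Let $Y$ be a closed connected $4$-manifold and let $b\ge1$. For all large $k$, the complement of $b$ disjoint open balls in $Y\#k\CPb$ carries a CCE metric. Every finitely presented group is the fundamental group of a CCE $4$-manifold with boundary $S^3$.
\end{cor}

The second statement holds because every finitely presented group is the fundamental group of a closed $4$-manifold. Next, $I(X,h)$ is unchanged by connected sum with $S^2\times S^2$ \cite[Proposition 3.3]{GHS}. So this invariant obstructs particular conformal infinities, but stably it never obstructs the manifold.

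\begin{cor}\label{corB}
Let $X$ and $m$ be as in Theorem \ref{main}(b), with $X$ spin, and suppose that $I(X,h)\ne0$. For every $k\ge m$ the manifold $X\#k(S^2\times S^2)$ carries CCE metrics, although none of them has conformal infinity $[h]$.
\end{cor}

The proof builds the metric one handle at a time, and lets the conformal infinity change at each step. Mazzeo and Pacard \cite{MP} treated boundary connected sums, and asked whether CCE manifolds can also be joined along submanifolds of the boundary. We glue along circles and tori. Gluing along a circle gives a $2$-handle. The main difficulty is a $3$-handle, which creates a thin wall between two parts of the boundary; the natural Einstein metric on such a wall requires the wall to be hyperbolic. We make part of the core of the $3$-handle hyperbolic by Dehn surgery on one knot. In dimension four this surgery costs one extra $2$-handle, and that $2$-handle can be absorbed into a connected summand.

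Several of the ingredients have been used before. Black hole metrics were used as gluing blocks by Anderson \cite{An1}, Craig \cite{Cr} and Fine--Premoselli \cite{FP}. The slow change of a warping exponent from $1$ to $-1$ in our $2$-handle follows the surgery necks of Ammann--Dahl--Humbert \cite{ADH}. The walls are attached in the manner of a Klein--Maskit combination. The linear analysis rests on Koiso's identity \cite{Ko} and weighted $L^2$ estimates, in the spirit of \cite{Lee,FP,HJ}.

We do not prove that $X$ itself carries a CCE metric when $3$-handles are present. Even the case $X=S^3\times[0,1]$ is left open; see Remark \ref{limit}.

The paper is arranged as follows. Section \ref{sec:linear} proves a Vanishing Lemma for the linearized Einstein operator on three kinds of model spaces. In Section \ref{sec:ex} we state three propositions and deduce Theorem \ref{main} from them. Two of these are gluing results, proved in Section \ref{sec:gluing}. The third provides the knots, and is proved in Section \ref{sec:knots}.

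\section{The linearized operator}\label{sec:linear}

We call a metric $g$ on $\mathring X$ \emph{asymptotically hyperbolic} (AH) if $w^2g$ extends to a smooth metric on $X$ for which $|dw|=1$ along $\p X$. Let $P_g=\Delta_L+6$, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric $2$-tensors. If $\Ric_g=-3g$, then
\[
P_g=\nabla^*\nabla-2\mathring R,\qquad (\mathring Ru)_{ij}=R_{ikjl}u^{kl},
\]
with the sign convention $\mathring Rg=\Ric_g$.

\begin{defn}\label{nondeg}
An AH Einstein metric is \emph{nondegenerate} if $P_g$ has trivial kernel in $L^2$. A compact $4$-manifold, possibly disconnected, is \emph{admissible} if each of its components has non-empty boundary and carries a nondegenerate AH Einstein metric.
\end{defn}

For $\delta\in\R$ let $C^{i,1/2}_\delta$ be the space of symmetric $2$-tensors for which
\[
\|u\|_{i,\delta}=\sup_{p\in\mathring X}\ w(p)^{-\delta}\,\|\exp_p^*u\|_{C^{i,1/2}(B)}
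\]
is finite. Here $B\subset T_pX$ is a ball whose radius is small in terms of a curvature bound. Pulling back by $\exp_p$ makes the injectivity radius irrelevant. We will use the following two results.

\begin{thm}[{\cite[Theorem C and Proposition D]{Lee}}]\label{lee}
If $g$ is an AH metric on a $4$-manifold and $0<\delta<3$, then $P_g\colon C^{2,1/2}_\delta\to C^{0,1/2}_\delta$ is Fredholm of index zero, and its kernel is the $L^2$ kernel.
\end{thm}

\begin{thm}[{\cite[Theorem A]{CDLS}}]\label{cdls}
Let $g$ be a CCE metric on a $4$-manifold such that $w^2g$ is of class $C^2$ on $X$ and induces a smooth metric on $\p X$. Then after pulling back by a $C^1$ collar diffeomorphism, $g$ is smoothly conformally compact.
\end{thm}

The collar diffeomorphism may change the smooth structure along the boundary, but not the diffeomorphism type of $X$.

On a manifold with $\Ric=-3g$, let $V$ be the function
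\[
V=3-(\text{largest eigenvalue of }\mathring R).
\]
On a hyperbolic manifold $V=2$.

\begin{lem}\label{koiso}
Let $(Z,g)$ be complete, with $\Ric_g=-3g$ and bounded curvature, and let $P_gu=0$. If $\eta$ is locally Lipschitz and both $\eta|u|$ and $|d\eta||u|$ are in $L^2$, then
\begin{equation}\label{agmon}
\int_Z V\eta^2|u|^2\le\int_Z|d\eta|^2|u|^2.
\end{equation}
\end{lem}

\begin{proof}
For a compactly supported symmetric tensor $v$, put $(d^\nabla v)_{kij}=\nabla_kv_{ij}-\nabla_iv_{kj}$. Integrating by parts and commuting derivatives gives Koiso's identity \cite{Ko}
\[
\int\langle P_gv,v\rangle=\int\Big(\tfrac12|d^\nabla v|^2+|\delta v|^2+3|v|^2-\langle\mathring Rv,v\rangle\Big)\ge\int V|v|^2.
\]
If $\eta$ has compact support and $v=\eta u$, the left side equals $\int|d\eta|^2|u|^2$. In general, multiply $\eta$ by cutoff functions whose gradients tend to zero uniformly.
\end{proof}

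Taking $\eta=1$ shows that the hyperbolic ball is nondegenerate.

We now describe three kinds of \emph{models} $(Z,g_Z,w_Z)$, each a complete Einstein manifold with a weight function.

\medskip
\noindent\textbf{Type I.} Let $g$ be a nondegenerate AH Einstein metric on $X$. Near the boundary write $g=x^{-2}(dx^2+h_x)$ as in \cite{GL}. Let $N$ be a closed manifold of dimension $d\le2$, and let $N\times D^{3-d}\subset\p X$ be an embedding. With $y\in D^{3-d}$, set
\[
\rho=(x^2+|y|^2)^{1/2}.
\]
Let $w_N$ be a defining function on $X\setminus N$ which equals $x/\rho$ near $N$. The model is $(\mathring X,g,w_N)$.

\medskip
\noindent\textbf{Type II.} The model is $\Hy^4=\{x>0,\ y\in\R^3\}$, with the metric $x^{-2}(dx^2+dy^2)$ and one of the weights $x$ or $x/(x^2+y_1^2)^{1/2}$.

\medskip
\noindent\textbf{Type III.} For $0\le\kappa\le1$ let $\Sigma_\kappa$ be the complete simply connected surface of curvature $-\kappa$. On $\{r\ge1,\ \theta\in\R/2\pi\Z\}$ put
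\[
\gamma_\kappa=\frac{dr^2}{f}+\beta^2f\,d\theta^2,\qquad f=r^2-\kappa-\frac{1-\kappa}{r},\qquad \beta=\frac{2}{3-\kappa}.
\]
Writing $r=\cosh s$ and $F=1+\frac{1-\kappa}{r(r+1)}$, we have
\[
\gamma_\kappa=F^{-1}\big(ds^2+(\beta F)^2\sinh^2s\,d\theta^2\big),
\]
and $\beta F=1$ at $s=0$. Hence $\gamma_\kappa$ is a smooth metric on a disk. Identify this disk with the open unit hemisphere so that $w=1/r$ is the height function. Then $w^2\gamma_\kappa$ is a smooth metric on the closed hemisphere which depends smoothly on $\kappa$. It has $|dw|=1$ on the equator, and it is round for $\kappa=1$. The model is the black hole metric
\[
g_\kappa=\gamma_\kappa+r^2g_{\Sigma_\kappa},\qquad\text{with weight }1/r.
\]

Let $q=(1-\kappa)/r^3$, and choose an orthonormal frame with $e_1,e_2$ tangent to the disk and $e_3,e_4$ tangent to $\Sigma_\kappa$. The curvature operator is diagonal in the basis $e_a\wedge e_b$. The sectional curvatures are $K_{12}=K_{34}=-1+q$, and $-1-q/2$ on the other four coordinate planes. Thus $\Ric=-3g_\kappa$, and the eigenvalues of $\mathring R$ are $-3$, $1-q$, $1+q/2$ and $1+2q$. Therefore
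\begin{equation}\label{Vbh}
V=2-2q=\frac{2(f+\kappa)}{r^2}.
\end{equation}

\begin{lem}[Vanishing Lemma]\label{vanishing}
On each model, a solution of $P_{g_Z}u=0$ with $|u|\le Cw_Z$ is zero.
\end{lem}

\begin{proof}
\emph{Type I.} Since the curvature tends to $-1$ at infinity, there is $x_1>0$ with $V\ge7/4$ on $\{x\le x_1\}$. For $\varepsilon<x_1$ let $\eta=\min\{1,(x/\varepsilon)^{5/4}\}$, extended by $1$ outside the collar. Then $|d\eta|\le\frac54\eta$. The function $\eta w_N$ is in $L^2$. Indeed, near $N$ the relevant integral is $\int x^{1/2}\rho^{-2}\,dx\,dy$, which converges because $(x,y)$ ranges over a half-space of dimension at least two. Now \eqref{agmon} gives
\[
\frac3{16}\int_{\{x\le x_1\}}\eta^2|u|^2\le C\int_{X\setminus\{x\le x_1\}}|u|^2,
\]
and the right side is finite and independent of $\varepsilon$. Letting $\varepsilon\to0$ shows that $u\in L^2$. So $u=0$ by nondegeneracy.

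\emph{Type II.} Let $\eta=e^{-5\ell/4}$, where $\ell$ is the distance from $(1,0)$. We have $e^{-\ell}\le2x/(1+x^2+|y|^2)$. So $\eta^2w_Z^2\,dv$ is bounded by a multiple of
\[
x^{1/2}\varrho^{-2}(1+x^2+|y|^2)^{-5/2}\,dx\,dy,
\]
where $\varrho=1$ or $\varrho=(x^2+y_1^2)^{1/2}$. This is integrable in both cases. As $V=2>(5/4)^2$, inequality \eqref{agmon} forces $u=0$.

\emph{Type III.} Let $\psi$ be a function on $\Sigma_\kappa$ with $\psi$ and $d\psi$ in $L^2$, and take $\eta=\psi/r$. The volume form is $\beta r^2\,dr\,d\theta\,dA$, so Lemma \ref{koiso} applies. Since $|d\eta|^2=r^{-4}(f\psi^2+|d\psi|_{\Sigma_\kappa}^2)$, we obtain from \eqref{Vbh}
\[
\int(f+2\kappa)\,\psi^2r^{-4}|u|^2\le\int|d\psi|^2_{\Sigma_\kappa}r^{-4}|u|^2.
\]
If $\kappa>0$, let $\psi=e^{-\sqrt\kappa\,\ell}$, where $\ell$ is the distance from a point of $\Sigma_\kappa$. Then $\int(f+\kappa)\psi^2r^{-4}|u|^2\le0$, so $u=0$. If $\kappa=0$, the right side is at most $C\int_{\R^2}|d\psi|^2$. This tends to zero along a sequence of logarithmic cutoff functions converging to $1$, so again $u=0$.
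\end{proof}

\section{Four-manifolds which carry CCE metrics}\label{sec:ex}

In this section we state three propositions and derive Theorem \ref{main} from them. The first handles the low indices.

\begin{prop}\label{handles}
If $X$ is admissible, then so is any manifold obtained from $X$ by attaching a handle of index $0$, $1$ or $2$.
\end{prop}

To state the second, let $A=T^2\times[0,1]$, where $T^2=\R^2/\Z^2$.

\begin{defn}\label{large}
A sequence of compact $3$-manifolds $W_j$ with $\p W_j=\p A$ has \emph{large cusps} if each $\mathring W_j$ has a complete hyperbolic metric with the following property. On a collar $[-\infty,t_j]\times\p A$ of the boundary $\{t=-\infty\}$, it is given by
\[
dt^2+e^{2t}\sigma_j,
\]
where $t_j\to\infty$ and the $\sigma_j$ are translation invariant metrics on the two tori which converge to a metric on $\p A$.
\end{defn}

\begin{prop}\label{walls}
Let $X$ be admissible, let $\p A\times D^1\subset\p X$ be an embedding, and let $W_j$ be a sequence with large cusps. For all large $j$, the manifold
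\[
X\cup_{\p A\times D^1}(W_j\times D^1)
\]
is admissible.
\end{prop}

Embed $A$ in the interior of $D^3$ as a neighborhood of an unknotted torus. Framings of knots in $A$ are then labeled by integers. We write $A(K,\nu)$ for the result of surgery on a knot $K\subset A$ with framing $\nu$.

\begin{prop}\label{knots}
There are knots $K_j\subset A$ and integers $n_j$ such that the sequence $A(K_j,\nu_j)$ has large cusps whenever $|\nu_j|\ge n_j$ for all $j$.
\end{prop}

Propositions \ref{handles} and \ref{walls} are proved in Section \ref{sec:gluing}, and Proposition \ref{knots} in Section \ref{sec:knots}. Together they allow us to attach a $3$-handle at the price of one $2$-handle.

\begin{lem}\label{three}
Let $X$ be admissible, and let $X'$ be obtained from $X$ by attaching a $3$-handle. There is a knot $K$, contained in a $3$-ball in $\p X'$, with the following property. For every $\nu$ of sufficiently large absolute value, attaching a $2$-handle to $X'$ along $K$ with framing $\nu$ gives an admissible manifold.
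\end{lem}

\begin{proof}
Write the $3$-handle as $D^3\times D^1$, attached along $S^2\times D^1$. The closure of $D^3\setminus A$ has two components $E_0$ and $E_1$. The outer one, $E_0$, is a collar of $S^2$ with a $1$-handle attached. The inner one, $E_1$, is a solid torus. Hence
\[
X_1=X\cup\big((E_0\cup E_1)\times D^1\big)
\]
is obtained from $X$ by attaching one $0$-handle and two $1$-handles. It is admissible by Proposition \ref{handles}, and
\[
X'=X_1\cup_{\p A\times D^1}(A\times D^1).
\]

We claim that for some $j$, the manifold $X_1\cup(A(K_j,\nu)\times D^1)$ is admissible for every $\nu$ with $|\nu|\ge n_j$. Otherwise we could choose an exception $\nu_j$ for each $j$, and the sequence $A(K_j,\nu_j)$ would contradict Propositions \ref{walls} and \ref{knots}. Fix such a $j$, and put $K=K_j$ and $W=A(K,\nu)$.

Let $C$ be the trace of the surgery, that is, $A\times D^1$ with a $2$-handle attached along $K\times\{1\}$ with framing $\nu$. This is a cobordism from $A$ to $W$ which is a product over $\p A$. Read in the opposite direction, $C$ is $W\times D^1$ with the dual $2$-handle attached to $W\times\{-1\}$. Thus
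\[
X_1\cup_{\p A\times D^1}C
\]
has two descriptions. It is $X_1\cup(W\times D^1)$ with a $2$-handle attached, and so it is admissible by Proposition \ref{handles}. It is also $X'$ with a $2$-handle attached, with framing $\nu$, along the knot $K\times\{1\}$ in the ball $D^3\times\{1\}\subset\p X'$.
\end{proof}

The extra $2$-handle can be completed to a closed summand by further $2$-handles.

\begin{lem}\label{absorb}
With $X'$ as in Lemma \ref{three}, the manifold $X'\#(S^2\times S^2)$ is admissible. So are $X'\#k\CP$ and $X'\#k\CPb$ for some $k$.
\end{lem}

\begin{proof}
We use standard Kirby calculus \cite[Section 5.1]{GS} inside the ball containing $K$. By Lemma \ref{three} and Proposition \ref{handles}, it suffices to describe each manifold as $X'$ with $2$-handles attached along a link in this ball, one component of which is $K$ with a framing of large absolute value.

Take $\nu$ even, and add a $0$-framed meridian of $K$. Sliding $K$ over the meridian unknots $K$ and reduces its framing to $0$. The result is the $0$-framed Hopf link, which describes $X'\#(S^2\times S^2)$.

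Next, suppose that $K$ can be unknotted by $u$ crossing changes, and take $\nu\le-1-4u$. Start with a $(-1)$-framed unknot, which describes $X'\#\CPb$. A blow-up adds a $(-1)$-framed circle around some strands of the knot and gives these strands a full left twist. It adds a summand $\CPb$, and lowers the framing of the knot by the square of the linking number. By encircling two strands at a crossing, with parallel or opposite orientations, we can change a crossing of either sign while lowering the framing by $4$ or $0$. By encircling one strand we lower the framing by $1$. In this way we reach a link which describes $X'\#k\CPb$ and has $K$, with framing $\nu$, as a component. The mirror argument, with $\nu\ge1+4u$, gives $X'\#k\CP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $X$ is connected and has non-empty boundary, it has a handle decomposition without $4$-handles. Order the handles by index. The union of those of index at most $2$ is connected, and it is admissible by Proposition \ref{handles}. Attach the $m$ handles of index $3$ one at a time, applying Lemma \ref{absorb} at each step. A connected sum in the interior does not change the boundary, so it does not affect the remaining handles. We conclude that $X\#m(S^2\times S^2)$ is admissible, and that $X\#k\CP$ and $X\#k\CPb$ are admissible for some values of $k$. Further summands $S^2\times S^2$, $\CP$ or $\CPb$ are added by attaching $2$-handles.
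\end{proof}

\begin{ex}
The complement of $m+1$ balls in $S^4$ consists of one $0$-handle and $m$ handles of index $3$. Hence the complement of $m+1$ balls in $\#m(S^2\times S^2)$ carries a CCE metric. For $m=1$ this is a simply connected Einstein $4$-manifold whose conformal infinity consists of two $3$-spheres.
\end{ex}

\begin{ex}
Let $Y$ be any closed connected spin $4$-manifold with $\widehat A(Y)\ne0$. For large $k$ the manifold $(Y\#k(S^2\times S^2))\setminus\mathring D^4$ carries CCE metrics. By \cite[Example 3.4]{GHS}, none of them has a conformal infinity of positive Yamabe invariant.
\end{ex}

\begin{rem}\label{limit}
A closed hyperbolic wall cannot produce $S^3\times[0,1]$ without stabilization. Suppose that $S^3\times[0,1]$ were obtained from $W\times D^1$, with $W$ closed and hyperbolic, by attaching handles of index $1$ and $2$. Then $H_2(W)=0$, so $W$ would be a rational homology sphere. There would be equally many handles of each index, and their incidence matrix would be nonsingular. By the theorem of Gerstenhaber and Rothaus \cite{GR}, the residually finite group $\pi_1(W)$ would inject into the trivial group. (This use of \cite{GR} goes back to Casson.) This is a limitation of the construction. It is not an obstruction to CCE metrics.
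\end{rem}

\section{A gluing lemma for CCE metrics}\label{sec:gluing}

We first give a general criterion for correcting approximate solutions. We then construct the approximate solutions needed for Propositions \ref{handles} and \ref{walls}.

\begin{lem}[Gluing Lemma]\label{gluing}
Let $X_j$ be compact $4$-manifolds with AH metrics $g_j$ and uniformly bounded defining functions $w_j$. Assume the following.
\begin{enumerate}
\item[(a)] For $i=0,1$, we have $\sup w_j^{-1}|\nabla^i(\Ric_{g_j}+3g_j)|\to0$.
\item[(b)] Every sequence of points $p_j\in\mathring X_j$, with $j\to\infty$ along any subsequence, has a further subsequence for which there are a model $(Z,g_Z,w_Z)$, open sets $U_j$ exhausting $Z$, and local diffeomorphisms $f_j\colon U_j\to\mathring X_j$ such that:
\begin{itemize}
\item $p_j=f_j(q_j)$ for a convergent sequence $q_j\in Z$;
\item $f_j^*g_j$ converges to $g_Z$, smoothly on compact sets;
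\item $(w_j\circ f_j)/w_j(p_j)$ converges, in the same sense, to a positive function which is bounded by a multiple of $w_Z$.
\end{itemize}
\end{enumerate}
Then $X_j$ is admissible for all large $j$.
\end{lem}

\begin{proof}
By (b), the curvature of $g_j$, the form $d\log w_j$, and their covariant derivatives up to any fixed order are uniformly bounded for large $j$. Norms are taken with respect to $g_j$ and $w_j$, and we write $P=P_{g_j}$.

\emph{Step 1: the linear estimate.} We claim that for large $j$
\begin{equation}\label{est}
\|u\|_{2,1}\le C\|Pu\|_{0,1}\qquad\text{for all }u\in C^{2,1/2}_1,
\end{equation}
with $C$ independent of $j$. If not, then along a subsequence there are $u_j$ with $\|u_j\|_{2,1}=1$ and $\|Pu_j\|_{0,1}\to0$. The interior Schauder estimates give a constant $c>0$ and points $p_j$ with $|u_j(p_j)|\ge c\,w_j(p_j)$. Apply (b) to these points. A subsequence of $f_j^*u_j/w_j(p_j)$ converges in $C^2_{\rm loc}$ to a non-zero tensor $u$ on $Z$ with $P_{g_Z}u=0$ and $|u|\le Cw_Z$. This contradicts Vanishing Lemma \ref{vanishing}.

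By \eqref{est} and Theorem \ref{lee}, $P$ has trivial $L^2$ kernel. It is therefore an isomorphism $C^{2,1/2}_\delta\to C^{0,1/2}_\delta$ for each $\delta\in(0,3)$. For $\delta=1$ the inverse is bounded uniformly in $j$.

\emph{Step 2: the Einstein equation.} Write $g=g_j$ and $w=w_j$. We use the Bianchi gauge of \cite{Bi}. Let $\mathcal B_gu=\delta_gu+\frac12d\operatorname{tr}_gu$, and
\[
Q(u)=\Ric_{g+u}+3(g+u)+\delta^*_{g+u}\mathcal B_gu.
\]
The linearization of $Q$ at $0$ is $\frac12P$. Since the weights are uniformly bounded, for small $u$ and $v$ we have
\[
\|Q(u)-Q(v)-\tfrac12P(u-v)\|_{0,1}\le C\big(\|u\|_{2,1}+\|v\|_{2,1}\big)\|u-v\|_{2,1}.
\]
By (a), $\|Q(0)\|_{0,1}\to0$. The contraction mapping principle now gives, for large $j$, a solution of $Q(u)=0$, and $\|u\|_{2,1}\to0$ as $j\to\infty$. The equation is elliptic, so $u$ is smooth in the interior.

Let $\tilde g=g+u$ and $\omega=\mathcal B_gu$. Applying $\mathcal B_{\tilde g}$ to the equation and using the contracted Bianchi identity gives
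\[
\nabla^*\nabla\omega-\Ric_{\tilde g}(\omega)=0,
\]
where $\nabla$ is the connection of $\tilde g$. For large $j$ the tensor $\Ric_{\tilde g}$ is negative definite, and $|\omega|\to0$ at infinity. The maximum principle gives $\omega=0$. Hence $\Ric_{\tilde g}=-3\tilde g$.

\emph{Step 3: regularity at the boundary.} Now fix $j$. We use the asymptotic construction of \cite{GL}. Let $\mathcal A_i$ be the space of symmetric tensors $v$ for which $w^{2-i}v$ is smooth on $X_j$, so that $|v|_g=O(w^i)$. Because $g$ is AH, $Q(0)\in\mathcal A_1$. If $v'\in\mathcal A_1$ and $v\in\mathcal A_i$ are pointwise small and $i\ge1$, then
\[
Q(v'+v)-Q(v')-\tfrac12Pv\in\mathcal A_{i+1}.
\]
The indicial roots of $P$ are $0,3,-1,4$ and $(3\pm\sqrt{33})/2$; see \cite[Section 2]{MP}. So $P$ induces an isomorphism of $\mathcal A_i/\mathcal A_{i+1}$ for $i=1,2$. Two corrections, cut off close to the boundary, therefore give a pointwise small $u_2\in\mathcal A_1$ with $Q(u_2)\in\mathcal A_3$.

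Let $v=u-u_2\in C^{2,1/2}_1$. If $v\in C^{2,1/2}_\delta$, then
\[
Q(u_2+v)-Q(u_2)-\tfrac12Pv\in C^{0,1/2}_{\delta+1}.
\]
As $Q(u_2+v)=0$, it follows that $Pv\in C^{0,1/2}_{\min\{\delta+1,3\}}$. By Step 1 we obtain first $v\in C^{2,1/2}_2$, and then $v\in C^{2,1/2}_{5/2}$. In smooth coordinates on $X_j$, the derivatives of order $i\le2$ of the components of $w^2v$ are thus $O(w^{5/2-i})$. Hence $w^2\tilde g$ is of class $C^2$ on $X_j$, and it induces the same smooth boundary metric as $w^2g$. By Theorem \ref{cdls}, $\tilde g$ is smoothly conformally compact after a change of collar.

\emph{Step 4: nondegeneracy.} As an operator $C^{2,1/2}_1\to C^{0,1/2}_1$, the difference $P_{\tilde g}-P$ has norm at most $C\|u\|_{2,1}$. By \eqref{est}, $P_{\tilde g}$ is injective on $C^{2,1/2}_1$ for large $j$. On the other hand, by Theorem \ref{lee} each element of its $L^2$ kernel is $O(w)$, and so lies in $C^{2,1/2}_1$ by the Schauder estimates. The $L^2$ kernel is therefore trivial.
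\end{proof}

\begin{proof}[Proof of Propositions \ref{handles} and \ref{walls}]
Attaching a $0$-handle amounts to adding a hyperbolic ball. We treat the other three cases together. Let $g$ be a nondegenerate AH Einstein metric on $X$. We are given an embedding $N\times D^{3-d}\subset\p X$, and wish to attach $B\times D^{3-d}$, where $\p B=N$. We also fix flat metrics $\sigma_j$ on $N$ and lengths $L=L_j\to\infty$, as follows.
\begin{itemize}
\item For a $1$-handle: $d=0$, $N$ is two points, $B$ is an interval, and $L=j$.
\item For a $2$-handle: $d=1$, $N=\R/2\pi\Z$, $B$ is a disk, $\sigma_j=dz^2$, and $L=j$.
\item For Proposition \ref{walls}: $d=2$, $N=\p A$, $B\cong W_j$, $\sigma_j$ is as in Definition \ref{large}, and $L=t_j/3$.
\end{itemize}
We use the notation $x,y,\rho,w_N$ of the model of Type I, and put $t=-\log\rho$. Let $\chi\colon\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Constants below do not depend on $j$.

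\medskip
\emph{Step 1: making the metric hyperbolic near $N$.} On $X\setminus\{t>3L\}$ let $w_j=w_N$. Let $g_j=g$ outside $\{t\ge L\}$, and on this set let
\[
g_j=x^{-2}\Big(dx^2+\big(1-\chi(t/L)\big)h_x+\chi(t/L)\big(dy^2+\sigma_j\big)\Big).
\]
Use coordinates $(x,y,z)$, with $z$ a linear coordinate on $N$. The coefficients of $x^2g_j$ are uniformly bounded and uniformly positive definite. On $\{t\ge L/2\}$ their derivatives of order $i\ge1$ are $O(L^{-1}\rho^{-i})$. Indeed, derivatives of $\chi(t/L)$ satisfy this bound, and so do bounded terms, because $\rho\le e^{-L/2}$ there.

A $g_j$-ball of bounded radius about a point $p$ has coordinate size $O(x(p))$, and $\rho$ is comparable to $\rho(p)$ on it. Freezing the coefficients of $x^2g_j$ at $p$ gives a hyperbolic metric. If $t(p)\ge L$, dilate the coordinates by $1/x(p)$. Then $g_j$ differs from this hyperbolic metric by $O(L^{-1}x(p)/\rho(p))$ in every $C^i$ norm on the ball. Since $g$ is Einstein, we conclude that
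\begin{equation}\label{error}
|\nabla^i(\Ric_{g_j}+3g_j)|\le C_i\,L^{-1}w_j
\end{equation}
on all of $X\setminus\{t>3L\}$.

Let $S$ be the closed unit hemisphere $\{x\ge0\}$ in the $(x,y)$-space $\R^{4-d}$. Let $g_S$ be its round metric, and $w=x/\rho$ its height function. The region $\{2L\le t\le3L\}$ is the product $S\times[2L,3L]\times N$, and on it
\begin{equation}\label{neck}
g_j=w^{-2}\big(g_S+dt^2+e^{2t}\sigma_j\big).
\end{equation}

\medskip
\emph{Step 2: the attached piece.} We will give $B$ a metric $g_B$ with a boundary collar $[2L,3L]\times N$, on which $g_B=dt^2+e^{2t}\sigma_j$. We then set
\[
X_j=(X\setminus\{t>3L\})\cup(S\times B),
\]
identifying the two copies of $S\times[2L,3L]\times N$. This is diffeomorphic to $X$ with $B\times D^{3-d}$ attached. On $S\times B$ we let $w_j=w$.

If $d=0$, let $B$ be an interval of length $3L$. If $d=2$, let $B$ be the hyperbolic manifold $\mathring W_j$ with the parts $\{t<2L\}$ of its cusps removed. In both cases put
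\[
g_j=w^{-2}(g_S+g_B).
\]
This agrees with \eqref{neck}. It is hyperbolic, since $g_B$ has locally the form $dt^2+e^{2t}dz^2$.

Now let $d=1$. Choose a smooth $c_0\colon\R\to[-1,1]$ with $c_0=1$ on $(-\infty,3]$, $c_0=-1$ on $[4,\infty)$, and $\int_3^4c_0=0$. Put $c(t)=c_0(t/L)$. For $2L\le t\le T=7L+\log2$, define
\[
a(t)=\exp\Big(\int_0^tc\Big)-\tfrac14\chi(t-5L)\,e^{t-7L},\qquad g_B=dt^2+a(t)^2dz^2.
\]
Then $a=e^t$ for $t\le3L$. The first term equals $e^{7L-t}$ for $t\ge4L$, so $a=\sinh(T-t)$ for $t\ge5L+2$. Thus $g_B$ is a smooth metric on a disk, and it is hyperbolic near the center $\{t=T\}$. With $r=1/w$ and $\kappa(t)=c(t)^2\in[0,1]$, put
\[
g_j=\gamma_{\kappa(t)}+r^2g_B\qquad\text{on }S\times B.
\]
This is smooth and AH. It agrees with \eqref{neck} for $t\le3L$, and it is hyperbolic for $t\ge5L+2$.

To estimate the error, fix $t_0\le5L+3$, and use the coordinates $\tau=t-t_0$ and $\zeta=a(t_0)z$. The surface with metric $d\tau^2+e^{2c(t_0)\tau}d\zeta^2$ has curvature $-\kappa(t_0)$. Let $g'$ be the Einstein metric $g_{\kappa(t_0)}$ over this surface. On any bounded range of $\tau$ we have $w^2(g_j-g')=O(L^{-1})$ in every $C^i$ norm, up to the boundary of $S$. This difference also vanishes at $\tau=0$. On a unit $g_j$-ball centered at a point with $\tau=0$ we have $|\tau|\le Cw$, and each derivative measured by $g_j$ carries a factor $w$. Hence $g_j-g'=O(L^{-1}w)$ there, with all derivatives. So \eqref{error} holds on $S\times B$ as well.

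In all three cases $g_j$ is an AH metric on $X_j$, the defining functions $w_j$ are uniformly bounded, and condition (a) of Gluing Lemma \ref{gluing} holds.

\medskip
\emph{Step 3: the limits.} It remains to check condition (b). We pass to subsequences without comment.

Suppose first that $p_j\in X\setminus\{t>5L/2\}$. Any $g_j$-ball of fixed radius about $p_j$ then lies in $X\setminus\{t>3L\}$ for large $j$. If $p_j$ stays in a compact subset of $\mathring X$, the limit is the model of Type I.

Otherwise $x(p_j)\to0$. Center the boundary coordinates at $p_j$ and dilate by $1/x(p_j)$. By the derivative bounds of Step 1, the metrics converge to $x^{-2}(dx^2+h_\infty)$, where $h_\infty$ has constant coefficients. If $x(p_j)/\rho(p_j)\to0$, or if $p_j$ stays away from $N$, the normalized weights converge to $x$. In the remaining case they converge to a multiple of $x/(x^2+|y-y_\infty|^2)^{1/2}$, where $y$ has $3-d\ge1$ components. After an affine change of the boundary coordinates which makes $h_\infty$ standard, this function is bounded by a multiple of $x/(x^2+y_1^2)^{1/2}$. So the limit is of Type II.

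Suppose next that $p_j=(s_j,b_j)\in S\times B$, where $b_j$ has distance at least $L/2$ from $\p B$. If $d=0$ or $d=2$, the exponential map of $B$ at $b_j$ is a local isometry from a ball of radius $L/2$ in $\R$ or $\Hy^3$, respectively. Under it, $g_j$ and $w_j$ pull back to $x^{-2}(dx^2+dy^2+dz^2)$ and $x/\rho$, with $p_j$ at $\rho=1$ and $z=0$. Dilating as above if $w(s_j)\to0$, we again get a limit of Type II.

If $d=1$, the curvature of $g_B$ is $-\kappa(t)+O(L^{-1})$, and the derivatives of $\kappa$ are $O(L^{-1})$. Pull back by the exponential map of $B$ at $b_j$. Then $g_B$ converges to the metric of some $\Sigma_\kappa$, and $w^2g_j$ converges to $w^2g_\kappa$, smoothly on compact subsets of $S\times\Sigma_\kappa$. If $w(s_j)$ stays bounded away from zero, the limit is of Type III. If $w(s_j)\to0$, dilating by $1/w(s_j)$ gives $\Hy^4$ with the weight $x$.

Gluing Lemma \ref{gluing} now shows that $X_j$ is admissible for all large $j$.
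\end{proof}

\section{Knots in $T^2\times[0,1]$ with large cusps}\label{sec:knots}

In this section we prove Proposition \ref{knots}. We rely on two results about hyperbolic $3$-manifolds. The first combines Myers's theorem \cite[Theorem 1.1]{My} with Thurston's hyperbolization of Haken manifolds \cite{Th2}.

\begin{thm}\label{myers}
In a compact connected orientable $3$-manifold whose boundary consists of tori, every knot is homotopic to a knot whose complement in the interior has a complete hyperbolic metric of finite volume.
\end{thm}

The second is Thurston's Dehn surgery theorem \cite[Section 5.8]{Th1}; see also \cite[Chapter E]{BP}.

\begin{thm}\label{dehn}
Let $H$ be an orientable complete hyperbolic $3$-manifold of finite volume, with a chosen cusp. All but finitely many Dehn fillings of this cusp have complete hyperbolic metrics of finite volume. As the filling slope tends to infinity, these metrics converge smoothly to that of $H$ on compact subsets of $H$, after isotopy. The marked flat structures of the other cusps converge as well.
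\end{thm}

\begin{proof}[Proof of Proposition \ref{knots}]
By Theorem \ref{myers} there is a knot $K_0\subset A$ with hyperbolic complement which represents $(1,0)\in\Z^2=\pi_1(A)$. Every flat metric on $T^2$ is isotopic to a translation invariant one. So we may assume that on a collar $[-\infty,0]\times\p A$ the hyperbolic metric is $dt^2+e^{2t}\sigma$, with $\sigma$ translation invariant on both tori.

For $j\ge1$ let
\[
\Phi_j=\begin{pmatrix}j&1\\-1&j\end{pmatrix},
\]
and let $\pi_j\colon A\to A$ be the covering $(z,s)\mapsto(\Phi_jz,s)$. The lattice $\Phi_j\Z^2$ is the kernel of the homomorphism
\[
\Z^2\to\Z/(j^2+1),\qquad(n_1,n_2)\mapsto n_1+jn_2.
\]
The deck group is therefore cyclic, and it is generated by the class of $K_0$. It follows that $K_j=\pi_j^{-1}(K_0)$ is connected.

The complement of $K_j$ covers that of $K_0$, so it is hyperbolic. On its two cusps at $\p A$ the metric is $dt^2+e^{2t}\Phi_j^*\sigma$, for $t\le0$. After translating $t$ by $\log j$, this becomes
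\[
dt^2+e^{2t}\sigma_j',\qquad t\le\log j,\qquad\text{where }\sigma_j'=(\Phi_j/j)^*\sigma.
\]
Since $\Phi_j/j$ tends to the identity matrix, $\sigma_j'\to\sigma$.

Now fix $j$, and apply Theorem \ref{dehn} to the cusp of $K_j$. For large $|\nu|$ the interior of $A(K_j,\nu)$ is hyperbolic. It contains an almost isometric copy of the compact collar $[\log j-2,\log j]\times\p A$, which cuts off its two cusps. Hence there is $n_j$ such that, for $|\nu|\ge n_j$, these cusps contain embedded regions $(-\infty,\log j-1]\times\p A$ with metric $dt^2+e^{2t}\sigma_{j,\nu}$. Here $\sigma_{j,\nu}$ is translation invariant and lies within $1/j$ of $\sigma_j'$. Any sequence $A(K_j,\nu_j)$ with $|\nu_j|\ge n_j$ thus has large cusps, with $t_j=\log j-1$.
\end{proof}

\end{document}
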